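\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\vac}{\mathbf 1}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

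\begin{document}

\begin{center}
{\Large\bf Higher spin currents and compatible fields\\ in four dimensions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that in a unitary four-dimensional conformal field theory with a stress tensor and discrete spectrum, every conserved symmetric current of spin at least three is bilinear in free massless fields, and that these fields decouple. Nothing is assumed about the number of conserved currents of spin two. This settles, in four dimensions, the general form of a problem of Maldacena and Zhiboedov. The proof uses a four-dimensional version of Li's notion of compatible vertex operators.
\end{abstract}

\section{Introduction}

By the Coleman--Mandula theorem \cite{CM}, a relativistic theory with nontrivial scattering has no conserved charges of higher spin. The corresponding question for conformal field theories was taken up by Maldacena and Zhiboedov \cite{MZ}. They considered a unitary three-dimensional theory with a conserved current of spin greater than two and exactly one conserved current of spin two, and argued that its currents have the correlation functions of free fields. Under the same uniqueness hypothesis, Alba and Diab \cite{AD1,AD2} reached this conclusion in four and more dimensions (see also \cite{BPST,LMP,St}).

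The uniqueness hypothesis fails already for two free scalars, and for any product of two theories. Without it the theory need not be free, since a free theory can be multiplied by an interacting one. One expects instead that the higher spin currents always belong to a free sector which decouples. Three-dimensional theories with two currents of spin two are discussed in \cite{MZ}, and theories with many stress tensors are explicitly left open in \cite{AD2}.

In this paper we prove the expected statement in four dimensions, starting from the usual Euclidean axioms (Theorem \ref{main}). Every unitary theory with a stress tensor $T$ and discrete spectrum has a canonical subtheory $W$ which contains all conserved symmetric currents of spin at least three. This subtheory is the algebra of invariants of finitely many free scalar, Weyl and Maxwell fields under a compact group. Moreover $T=T_W+T'$, where $T_W\in W$ and $T'$ is uncorrelated with $W$. We do not treat other dimensions, or currents of mixed symmetry.

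Our guiding idea comes from Li's paper \cite{Li}, which was motivated by Borcherds' higher dimensional vertex algebras \cite{B}. Li calls a family of vertex operators \emph{compatible} if the poles of each product can be cleared by a power of $\prod(x_i-x_j)$ that does not depend on the vector acted upon. He shows that this condition alone suffices to multiply the operators, by clearing poles and substituting, and that it is inherited by the products. We use it, with $x_i-x_j$ replaced by the Minkowski interval, in two ways. First we show that a higher spin charge forces part of the stress tensor to satisfy it, although the rest of the theory may have arbitrary anomalous dimensions. Then we take it as the defining property of a class of fields in several variables. The free fields, which are usually not local fields of the theory, are found in this class.

For the first step we study the charges that commute with a null translation. A higher spin charge generates a commutative algebra, much as coordinate algebras arise in root graded Lie algebras \cite{BM}. The unitarity bound for the Schr\"odinger algebra \cite{Pe} then shows that each state consists of finitely many massless particles and a remainder.

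The second step concerns theories with rational correlation functions, that is, the globally conformal invariant theories of Nikolov and Todorov \cite{NT,N}. Multilocal fields in such theories were studied in \cite{BN,BNRT,NRT}. It was proved in \cite{NRT} that scalar fields of dimension two are built from free fields. Stanev \cite{St} computed the four-, five- and six-point functions of $T$, found them to be free, and concluded that these theories are free. We need a statement about all fields, and we prove it using the Doplicher--Roberts theorem \cite{DR}.

Section 2 contains the axioms and the definition of $W$. In Section 3 we show that higher spin charges are detected by $W$. In Section 4 we bound the number of simultaneous poles of a field of twist two. In Section 5 we construct compatible multilocal fields. In Section 6 we identify $W$ and prove the main theorem.

\section{Charges and Huygens fields}

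In this section we fix the axioms and establish some general properties of conserved charges.

We use coordinates $x=(z,t,r)\in\C\times\C\times\C^2$ and put
\[
q(x)=zt-r\cdot r,\qquad \rho_{xy}=q(x-y),\qquad o=(i,i,0).
\]
The real points form Minkowski space. The points with imaginary time $(z+t)/2$ and real space coordinates form Euclidean space. The tube $\cT$ consists of the points whose imaginary part lies in the open forward cone; $q$ has no zero on $\cT$. Let $\g\cong\mathfrak{sl}_4$ be the conformal algebra, spanned by the translations $P_\mu$, the Lorentz algebra, the dilatation $D$ and the special conformal generators $K_\mu$. The letter $S$ will stand for an arbitrary product of further fields.

\begin{de}\label{cft}
A \emph{conformal field theory} is a $\g$-module $V=\bigoplus_{\Delta\ge0}V_\Delta$, graded by the eigenvalues of $D$, with $V_0=\C\vac$, with integer spins, and with $\bigoplus_{\Delta\le c}V_\Delta$ finite-dimensional for each $c$. It is equipped with multilinear \emph{correlators} $\la v_1(x_1)\cdots v_n(x_n)\ra$, real analytic at distinct Euclidean points, such that:
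\begin{enumerate}
\item[(C1)] They are symmetric, and covariant under the conformal group of $S^4$. Also $(P_\mu v)(x)=\p_\mu v(x)$, $\vac(x)=1$ and $\la1\ra=1$.
\item[(C2)] There are series $Y(u,x)v=\sum_\Delta Y_\Delta(u,x)v$, with $Y_\Delta(u,x)v\in V_\Delta$, such that
$\la u(x+y)v(y)S\ra=\sum_\Delta\la (Y_\Delta(u,x)v)(y)S\ra$.
The sum converges locally uniformly when $x+y$ is closer to $y$ than all points of $S$.
\item[(C3)] There is an antilinear involution $*$ of $V$, compatible with complex conjugation of $\g$ and of the correlators, such that $(u,v)=\la u^*(\bar o)v(o)\ra$ is positive definite.
\end{enumerate}
A \emph{subtheory} is a submodule containing $\vac$ and closed under $*$ and $Y$.
\end{de}

These are the usual axioms of a unitary theory (cf.\ \cite{KQR,Mo}). If a theory has Fermi fields, we take $V$ to be its bosonic part.

By \cite{Ma}, $V$ is an orthogonal sum of irreducible modules, each generated by a primary Lorentz multiplet of some \emph{type} $(\Delta,j_1,j_2)$. For a nontrivial module the \emph{twist} $\tau=\Delta-j_1-j_2$ satisfies $\tau\ge2$ if $j_1j_2\ne0$, and $\tau\ge1$ otherwise. The module is free over $\C[P_\mu]$ unless equality holds. Equality gives conserved currents in the first case, and \emph{massless} modules, on which $P^\mu P_\mu=0$, in the second. Let $h,\bar h\in\g$ correspond to $z\p_z+\frac12r\cdot\p_r$ and $t\p_t+\frac12r\cdot\p_r$. On an irreducible module each has least eigenvalue $\tau/2$, attained on a component of the primary.

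A \emph{closed form} is a polynomial $3$-form $j$ with values in $V$ such that $dj=0$, where $d$ acts on $V$ through the $P_\mu$. Its \emph{charge} is the operator $Q_jv=\int_{S^3}Y(j,x)v$, integrated over a Euclidean sphere. Exact forms have charge zero. Put $Q_x=e^{-x\cdot P}Qe^{x\cdot P}$. Deforming spheres gives
\begin{equation}\label{der}
QY(u,x)v=Y(Q_xu,x)v+Y(u,x)Qv,\qquad [Q,Q_j]=Q_{Qj},
\end{equation}
where $(Qj)(x)=Q_xj(x)$. It also shows that correlators are invariant under charges. In particular the adjoint of a charge is a charge.

A \emph{current of spin} $d+1$ is a primary of twist two with $j_1=j_2=(d+1)/2$, where $d\ge0$. Contracted with the conformal Killing tensors, it gives closed forms. These make up the irreducible $\g$-module $Y_d$ whose highest weight is $d$ times the highest root, and no nonzero one is exact. A \emph{stress tensor} is a current $T=T^*$ of spin two whose charges give the action of $\g$. From now on $V$ has a stress tensor.

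\begin{lem}\label{skew}
For closed forms $j,j'$, the form $Q_jj'+Q_{j'}j$ is exact. Consequently a current of spin at least two whose charges vanish is zero.
\end{lem}

\begin{proof}
Pull back the closed form $j(x)\wedge j'(y)$ under $x=c+(1-s)\xi$, $y=c-s\xi$, where $0\le s\le1$ and $|\xi|=\varepsilon$. Expand it in fields at $c$ and integrate over $s$ and $\xi$. By Stokes' theorem, the differential of the resulting $2$-form in $c$ is, up to sign, $Q_jj'+Q_{j'}j$. Keep the terms of order $\varepsilon^0$, which are finite in number.

For the last assertion let $j'$ come from $T$. If $Q_j=0$, then $Xj$ is exact for all $X\in\g$, and $\g Y_d=Y_d$ for $d\ge1$.
\end{proof}

\begin{lem}\label{minimal}
The Lie algebra $\mathfrak h$ generated by the charges of all currents is a sum of copies of the modules $Y_d$.
\end{lem}

\begin{proof}
Consider an irreducible constituent of $[Y_d,Y_{d'}]$. By \eqref{der} it consists of charges. A closed form splits into closed forms with values in irreducible submodules of $V$. For a free or trivial submodule the form is exact, by the Koszul or the de Rham complex.

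For any other submodule, the centre of $U(\g)$ acts on the charge by the infinitesimal character of that submodule. Up to duality, a finite-dimensional module with such a character has Dynkin labels $(2j_1-1,0,2j_2-1)$ in twist two, and $(2j_1+2j_2-2,0,0)$ in twist one. So the middle label of our constituent is zero.

Finally, $Y_d\subset S^d\C^4\otimes (S^d\C^4)^*$. Hence a $GL_4$ highest weight in $Y_d\otimes Y_{d'}$ has sum zero, at most two positive entries and at most two negative entries. If its middle entries agree, it is $(c,0,0,-c)$.
\end{proof}

By covariance, $Y_\Delta(u,x)v$ is a finite sum of terms $H(x)q(x)^\alpha$, with $H$ a homogeneous harmonic polynomial. The exponents $\alpha$ are bounded below independently of $\Delta$. Indeed, after a Lorentz transformation we may assume $H(1,0,0)\neq0$; we then put $r=0$ and use $\bar h\ge0$.

\begin{de}
An element $u\in V$ is a \emph{Huygens field} if $Y(u,x)v\in V[[x]][q^{-1}]$ for all $v\in V$, that is, if all the exponents $\alpha$ are integers. We denote the space of Huygens fields by $W$.
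\end{de}

\begin{prop}\label{huy}
The space $W$ is a subtheory, stable under all charges. Its correlators are rational, with poles only on $\rho_{x_ix_j}=0$, of order bounded in terms of $v_i$ and $v_j$ alone. The charges of a current orthogonal to $W$ annihilate $W$. In particular, the orthogonal projection $T_W$ of $T$ is a stress tensor of $W$.
\end{prop}

\begin{proof}
Stability under $*$ is clear. Stability under $Q$ follows from \eqref{der}, by induction on the degree of $Q_x$ in $x$.

Let $u\in W$ be primary, and let $S$ consist of three arbitrary fields at $y_1,y_2,y_3$. For large $k$, consider $f(x)=\prod_i\rho_{xy_i}^k\la u(x)S\ra$ as a section of a homogeneous bundle on $S^4$. We claim that $f$ extends holomorphically to the complex quadric $\mathcal Q$ which complexifies $S^4$.

A point $x\in\mathcal Q$ determines the Euclidean $2$-sphere $\Sigma_x=\{w:\rho_{wx}=0\}$, which is a point if $x$ is Euclidean. The Lie ball of a ball $B$ is $\{x:\Sigma_x\subset B\}$. Suppose that $B$ contains at most one $y_i$. By (C2), after a conformal transformation, $f$ is a convergent series of homogeneous polynomials on $B$. Such a series converges on the Lie ball. Two of these extensions agree: after moving to infinity a point outside both balls, the two Lie balls are convex and stable under conjugation.

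Now move $\Sigma_x$ to a plane and project along that plane. Then $x$ lies in one of our Lie balls unless the origin lies on all three segments joining the images of the $y_i$. The exceptional $x$ form a closed semialgebraic set of real codimension at least three. Such a set is removable \cite{Sh}, which proves the claim.

Thus $f$ is a polynomial of bounded degree. For $u,v\in W$ it follows that each matrix element of $u(x)v(y)$ is a rational function. Hence $Y(u,x)$ and $Y(v,y)$ commute after multiplication by a power of $\rho_{xy}$, and the coefficients of $Y(u,x)v$ lie in $W$. So $W$ is a vertex algebra in the sense of \cite{N}, and its correlators have the stated form.

If $J\perp W$, then $\la J(x)u(y)v(y')\ra=0$ for $u,v\in W$, by (C2). The charges of $J$ preserve $W$, so they annihilate it.
\end{proof}

\section{Higher spin charges and massless particles}

In this section we prove that a nonzero charge of higher spin cannot annihilate $W$.

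Choose Chevalley generators $e_i,f_i$ of $\g$ such that those with $i=1,3$ generate the Lorentz algebra, $\s=\la e_2,h,f_2\ra$ is the $\mathfrak{sl}_2$ acting on $z$, and $P=i\p_t$ is a highest root vector. Let $E^+$ and $E^-$ be the $\s$-doublets generated by $e_3$ and $e_1$. On $E=E^+\oplus E^-$ we have $[y,y']=\omega(y,y')P$, with $\omega$ symplectic. Put
\[
\p=\ad f_1,\quad \bp=\ad f_3,\quad \pi=\p P\in E^+,\quad \bar\pi=\bp P\in E^-,\quad e=\p\bp P\in\C e_2.
\]

In this section adjoints are taken for the form $(e^{cf_2}u,e^{cf_2}v)$, where $c$ is chosen so that $h$ is Hermitian. This is possible because $\la h,f_2\ra$ and its adjoint are opposite Borel subalgebras of $\s$. Then $P$ is Hermitian, and $E$ and $\s$ are stable under adjoints.

By Lemma \ref{minimal}, an element of $\mathfrak h$ which commutes with $E$ is a sum of highest weight vectors. So it commutes with $\s$ and with the rotations of the $r$-plane. In particular:
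\begin{equation}\label{rule}
\text{elements of $\mathfrak h$ of nonzero $h$-weight are determined by their brackets with $E$.}
\end{equation}

Let $\mathfrak m=\s\oplus S^2E^+\oplus S^2E^-\subset\mathfrak{sp}(E)$, where $y^2$ acts as $\ad(y^2/P)$. Let $b\in\mathfrak h$ be a highest weight vector of type $Y_d$. We define $b(y)$ for $y\in E$ and $b(X)$ for $X\in\mathfrak m$ by $\s$-equivariance, by the formulas
\begin{equation}\label{multi}
b(\pi)=\frac{\p b}{d},\qquad b(e)=\frac{\p\bp b}{d^2},\qquad b(\pi^2)=\frac{\p^2b}{d(d-1)},
\end{equation}
and by their barred versions. The last formula is used only for $d\ge2$. Then
\[
[y,b(y')]=\omega(y,y')b,\qquad [b(X),y]=b(Xy).
\]

We now fix a nonzero Hermitian highest weight vector $a\in\mathfrak h$ of type $Y_{k+1}$, with $k\ge1$. Put $d_n=1+nk$.

\begin{lem}\label{powers}
The Lie algebra $\mathfrak k$ generated by $\g$ and $a$ contains Hermitian elements $a_0=P,\ a_1=a,\ a_2,\dots$, where $a_n$ is a highest weight vector of type $Y_{d_n}$, with the following properties. They commute with each other and with all $a_n(y)$ and $a_n(X)$. Furthermore,
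\[
[a_m(y),a_n(y')]=\omega(y,y')a_{m+n},\qquad [a_m(X),a_n(y)]=a_{m+n}(Xy),
\]
and $[a_1(h),a_n(X)]=a_{n+1}([h,X])$ if $X$ has nonzero weight.
\end{lem}

\begin{proof}
Let $b,c$ be commuting highest weight vectors. Then $[b,c(y)]$ commutes with $E$ and lies in a doublet, so it is zero. In the same way $[b,c(X)]=0$.

Next, $[b(y),c(y')]$ commutes with $E$, so it is invariant under $\s$ and under rotations. Hence it vanishes on $E^\pm\times E^\pm$, and on $E^+\times E^-$ it has the form $\omega(y,y')\,b\cdot c$. This defines a product, with unit $P$. By \eqref{rule}, for $X\in\s$ the bracket $[b(X),c(y)]$ equals $(b\cdot c)(Xy)$ if $y\in E^-$, and $(c\cdot b)(Xy)$ if $y\in E^+$.

If $b'$ commutes with $b$ and $c$, then it commutes with $b\cdot c$. Applying $\ad b'(X)$ to $[b(y),c(y')]$ gives $(b\cdot b')\cdot c=b\cdot(b'\cdot c)$. So the powers $a_n$ of $a$ are well defined and commute. The remaining relations follow from \eqref{rule}. Taking adjoints in the first relation shows inductively that $a_n$ is Hermitian.
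\end{proof}

The algebra $\mathfrak k$ is closed under adjoints, so $V$ is a direct sum of irreducible $\mathfrak k$-modules. Let $M$ be one of them, and let $h_0$ be the least eigenvalue of $h$ on $M$.

The Lorentz transforms of $a_n$ form a polynomial $a_n[\xi]$ of degree $d_n$ in a null vector $\xi$. All the $a_n[\xi]$ commute. Indeed, $[a_m[\xi],a_n[\xi']]$ is translation invariant and has dimension $d_m+d_n$. By Lemma \ref{minimal} it lies in the top Lorentz component, which is generated by $[a_m,a_n]=0$. Let $A\subset U\subset\End M$ be the algebras generated by the $a_n$ and by the $a_n[\xi]$, respectively.

\begin{prop}\label{particles}
The algebra $A$ is a domain, and $M$ is torsion free over $A$. Let $\K$ be an algebraic closure of the field of fractions of $A$. There are $p_0,\dots,p_N\in\K$ and constants $\mu_1,\dots,\mu_N\in\C^*$, with the elements $m_i=\mu_ip_i^k$ $(1\le i\le N)$ distinct and nonzero, such that:
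\begin{enumerate}
\item[(a)] $a_n=\delta_{n0}p_0+\sum_{i=1}^Nm_i^np_i$, and at most $2h_0$ of $p_0,\dots,p_N$ are nonzero.
\item[(b)] On $M_\K=M\otimes_A\K$ there are $N$ commuting Heisenberg algebras, with $[y^{(i)},y'^{(i)}]=\omega(y,y')p_i$, such that
\[
a_n(y)=\sum_im_i^ny^{(i)},\qquad a_n(X)=\sum_im_i^nX^{(i)}\qquad(n\ge1).
\]
Here $X\mapsto X^{(i)}$ is the oscillator realization of $\mathfrak{sp}(E)$. If $p_0=0$, then $X=\sum_iX^{(i)}$ for $X\in\s$.
\item[(c)] If $p_0=0$, there are null vectors $\mathbf p_i$, with components in $U\otimes_A\K$, such that $a_n[\xi]=\sum_i\mu_i^n(\mathbf p_i\cdot\xi)^{d_n}$ for all $n\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Each $f\in A$ is normal, so $\ker f=\ker f^2$. Let $X$ be $D$ or a Lorentz generator. Then $[X,f]\in U$ commutes with $f$, so $X\ker f\subset\ker f^2$. Since $f$ also commutes with $\s$ and $a$, its kernel is a $\mathfrak k$-submodule. This proves the first assertion.

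Suppose that the matrix $(a_{m+n})$ has a nonzero principal minor $\delta$ of size $l$. After inverting $\delta$, the corresponding $a_n(y)$ generate a Weyl algebra with $2l$ oscillators. Subtracting the oscillator realization from $\s$ gives a second copy $\s'$ of $\mathfrak{sl}_2$. A vector $v\in M$ with $hv=h_0v$ is a lowest weight vector for $\s'$, of weight $h_0-l/2$. Hence $\|\delta e'v\|^2$ is a positive multiple of $(h_0-l/2)\|\delta v\|^2$, where $e'\in\s'$ corresponds to $e$. So the matrix has rank at most $2h_0$.

Write $a_g=\sum g_na_n$ for a polynomial $g=\sum g_ns^n$. The kernel of the form $(g,g')\mapsto a_{gg'}$ is a nonzero ideal of polynomials, stable under adjoints. Suppose that $g$ has Hermitian coefficients in $A$ and $a_{g^2}=0$. Then $a_g(e_1)$ is normal and locally nilpotent, hence zero, and so $g$ lies in the ideal. Thus the ideal is radical. This gives (a), for some distinct nonzero $m_i$ and nonzero $p_1,\dots,p_N$.

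The derivations $\p,\bp$ of $U$ extend to $U\otimes_A\K$. By (a) and \eqref{multi}, each of the sequences $a_n(\pi)$, $a_n(e)$, $a_n(\pi^2)$, $n\ge1$, has the form $\sum_ir_i(n)m_i^n$. Here the $r_i$ are rational functions with values in a finite-dimensional $\K$-space. The $\K$-linear map $\ad a_1(h)$ shifts each sequence, up to a nonzero factor. So each sequence satisfies a linear recurrence with constant coefficients, and the $r_i$ must be polynomials.

For $a_n(\pi)$ we have $r_i=(\p p_i+np_i\,\p m_i/m_i)/d_n$. As $k\neq0$, this is a polynomial only if $\mu_i=m_i/p_i^k$ is annihilated by $\p$. Likewise $\bp\mu_i=0$. Put $\pi^{(i)}=\p p_i$ and $\bar\pi^{(i)}=\bp p_i$. For the other two sequences we then find
\[
r_i=\frac{\pi^{(i)}\bar\pi^{(i)}}{p_i}+\frac1{d_n}\Big(\p\bp p_i-\frac{\pi^{(i)}\bar\pi^{(i)}}{p_i}\Big),
\qquad
r_i=\frac{(\pi^{(i)})^2}{p_i}+\frac{\p^2p_i}{d_n-1}.
\]
The second term must vanish in both cases, and similarly $\bp^2p_i=0$. So $p_i,\p p_i,\bp p_i,\p\bp p_i$ are the components of a null vector, which gives (c). Applying $\ad f_2$ and Lemma \ref{powers} gives (b).

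Finally, let $\sigma$ be a symmetric polynomial in the $\mu_i$. It lies in the field of fractions of $A$, has weight zero, and commutes with $\s$, $E$, $f_1$, $f_3$ and $a$. So $\{v\in M:\sigma v\in M\}$ is a nonzero submodule. By Schur's lemma $\sigma\in\C$, and hence $\mu_i\in\C$.
\end{proof}

We come to the first key result.

\begin{thm}\label{two}
If $N=2$ and $p_0=0$, then $M\subset W$.
\end{thm}

\begin{proof}
Fix $\Delta',\Delta''$. For $v\in M$ let $Z(v,x)\in\Hom(V_{\Delta'},V_{\Delta''})$ be the sum of the terms $Hq^\alpha$ of $Y(v,x)$ with $\alpha\notin\Z$. The first identity in \eqref{der} holds separately for such terms. Let $M'$ be the $U$-module generated by a finite-dimensional, graded, Lorentz invariant subspace of $M$.

We first show that $Z(fM',x)=0$ for some nonzero $f\in A$. Since $M'$ is stable under translations, it suffices to take $x=(1,1,0)$. Let $u\in V_{\Delta'}$ and $\varphi\in V_{\Delta''}^*$ be eigenvectors of $h$, and put $\lambda(v)=\varphi(Z(v,x)u)$. Write $\tilde X=X_x$.

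By \eqref{der}, $\lambda\circ\tilde h=\kappa\lambda$ for some number $\kappa$. If $hv=h_vv$, then on the plane $r=0$ the matrix element is proportional to $z^{\kappa-h_v}$. Hence
\begin{equation}\label{integral}
\lambda(v)=0\quad\text{if }\kappa-h_v\in\Z.
\end{equation}

Let $X_\pm\in S^2E^\pm$ be nonzero of $h$-weight zero. They generate an $\mathfrak{sl}_2$, whose coroot we denote by $\ell$. In the oscillator realization, $(2h)^2$ is the Casimir element of this $\mathfrak{sl}_2$ that takes the value $m^2$ on the $m$-dimensional module. Thus
\begin{equation}\label{parity}
2h^{(i)}\equiv\ell^{(i)}+1\pmod 2\quad\text{wherever $X_\pm^{(i)}$ act locally nilpotently.}
\end{equation}
This applies in particular to $M_\K$. Put $\ell'=\ell^{(1)}+\ell^{(2)}$.

Apply Proposition \ref{particles}(b) to the irreducible components of $u$. It shows that for some $c$, all products of $c$ operators $a_n(X_+)$, $n\ge1$, annihilate $u$. Long products also annihilate $\varphi$, because these operators raise $\Delta$. The same holds for $X_-$. So for large $c$, $\lambda$ vanishes on the image of $\tilde h-\kappa$ and on the image of every product of $c$ operators $\widetilde{a_n(X_\pm)}$ of one sign.

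Consider the right ideal generated by these operators, in the algebra generated by $A$, $\s$ and all $a_n(y)$, $a_n(X)$. Over $\K$ it contains $(\tilde X^{(i)}_\pm)^c$, because the $m_i$ are distinct and nonzero. So \eqref{parity} applies to the quotient by this ideal, with $\tilde h^{(i)}$ in place of $h^{(i)}$. Consequently the ideal contains $g(\ell')$ over $\K$, for a nonzero $g\in\C[s]$ whose roots lie in $2\kappa+2\Z$. Clearing denominators, we get $\lambda\circ f_1g(\ell')=0$ with $0\ne f_1\in A$.

If $v\in M$ is an eigenvector of $h$ and $\ell'$, then its $\ell'$-eigenvalue lies in $2h_v+2\Z$. Together with \eqref{integral}, this gives $\lambda(f_1v)=0$. Now $M'$ is finitely generated over $U$, and the generators $\p^i\bp^ja_n$ of $U$ are eigenvectors of $\ad\ell'$. So $f_2M'$ lies in the span of such vectors $v$, for some nonzero $f_2\in A$. We take for $f$ the product of the elements $f_1f_2$ over bases of $V_{\Delta'}$ and $V_{\Delta''}^*$.

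The ideal $\mathfrak a=\{g\in U:Z(gM',x)=0\}$ is invariant under Lorentz transformations and dilatations, and contains $f$. We claim that $P^\mu P_\mu$ lies in every prime $\mathfrak p\supset\mathfrak a$.

Suppose not. By Proposition \ref{particles}(c), $U/\mathfrak p$ is a quotient of a ring of polynomial functions of two null vectors $\mathbf p_1,\mathbf p_2$. Extend the quotient map to a place of their function field. If one $\mathbf p_i$ is infinite at this place, then so is the other, since their sum is finite. For generic $\xi$ the identity
\[
a_0=(m_1^{-1}+m_2^{-1})a_1-(m_1m_2)^{-1}a_2
\]
then gives $a_0[\xi]\in\mathfrak p$, a contradiction. So the place gives a pair of null vectors with $\mathbf p_1\cdot\mathbf p_2\ne0$, at which all transforms of $f$ vanish. But such pairs form a single dense orbit, and $f\ne0$. This proves the claim.

It follows that $Z(v,x)$ is annihilated by a power of the wave operator $\Box$. In a suitable normalization,
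\begin{equation}\label{box}
\Box(Hq^\alpha)=\alpha(\alpha+\deg H+1)Hq^{\alpha-1}.
\end{equation}
Since $\alpha\notin\Z$, we obtain $Z(v,x)=0$.
\end{proof}

\begin{thm}\label{detect}
Every current of spin at least three belongs to $W$.
\end{thm}

\begin{proof}
We first show that $aW\ne0$. If $T$ has a nonzero component in $M$, then $h_0\le1$. So either $N\le1$, or $N=2$ and $p_0=0$. In the second case $M\subset W$ and $aM\ne0$, and we are done.

Otherwise $(a_1a_3-a_2^2)T=0$, so $\ad a_1\ad a_3-(\ad a_2)^2$ annihilates $\g$. Take $K=[f_1,[f_3,f_2]]$. We have $[f_1,a_n]=d_na_n(\pi)$, and $[[f_3,f_2],a_n]$ is a fixed nonzero multiple of $d_na_n(e_1)$. By Lemma \ref{powers}, $[a_m,[a_n,K]]$ is therefore a fixed nonzero multiple of $d_md_na_{m+n}$. Since $d_1d_3-d_2^2=-k^2$, we get $a_4=0$. But $a_{2n}=0$ makes $a_n(e_1)$ normal, hence zero, and so $a_n=0$. Thus $a=0$, a contradiction.

Now let $J$ be a current of spin at least three. Subtracting its projection on $W$, we may assume $J\perp W$. By Proposition \ref{huy}, its highest weight charge $b$ annihilates $W$. So does $b^\dagger$, because it preserves $W$. By the above, the Hermitian and skew Hermitian parts of $b$ vanish. Hence $J=0$ by Lemma \ref{skew}.
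\end{proof}

\section{Poles of fields of twist two}

In this section we show that a field of twist two has at most two simultaneous poles. From here until Theorem \ref{main} we work inside $W$, and we write $T$ for $T_W$.

For a finite set of variables, called \emph{points}, put $\cR=\C[x_i][\rho_{x_ix_j}^{-1}]$. A pair of points is an \emph{edge}, and a set of edges through one point is a \emph{star}. Let $\cR^\epsilon\subset\cR$ consist of the functions with no pole along the edge $\epsilon$.

We say that $F$ \emph{has a $\Gamma$-pole} if $F\notin\sum_{\epsilon\in\Gamma}\cR^\epsilon$. The \emph{valence} of $F$ at $w$ is the largest size of a star $\Gamma$ at $w$ such that $F$ has a $\Gamma$-pole. We write $\cP=\C[\xi][q^{-1}]/\C[\xi]$, and identify $\cP$ with the span of the $Hq^{-m}$, $m\ge1$. A homogeneous function of negative degree is determined by its class in $\cP$.

\begin{lem}\label{pf}
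Let $F\in\cR$ and let $w$ be a point. Then $F=\sum_\Gamma F_\Gamma$, summed over the stars at $w$, where $F_\Gamma$ has poles at $w$ only along $\Gamma$ and has no worse pole than $F$ along any edge. If $F$ has no $\Gamma$-pole, then $F_{\Gamma'}=0$ for all $\Gamma'\supset\Gamma$.
\end{lem}

\begin{proof}
Clear the denominators not involving $w$. Use $w$ and $\xi_j=x_j-w$ as coordinates, and decompose each $\C[\xi_j][q^{-1}]$ as $\C[\xi_j]\oplus\cP$. This gives the $F_\Gamma$.

Take the quotient by the functions regular along some edge of $\Gamma$. It is filtered by copies of the coordinate ring of an open subset of
\[
Z_\Gamma=\{\rho_\epsilon=0:\epsilon\in\Gamma\}.
\]
This variety is integral, and no other $\rho$ vanishes on it. So the cleared denominators are not zero divisors on the quotient, and the last assertion follows.
\end{proof}

\begin{lem}\label{cont}
Let $X(p)$ be a holomorphic function with values in a Hilbert space, and let $p_0$ lie in the closure of its domain. Suppose that $(X(p'),X(p))$ extends to a holomorphic function of $(\bar p',p)$ near $(\bar p_0,p_0)$. Then $X$ continues to a neighbourhood of $p_0$. In particular, no rational function of the form $(v,X(p))$ has a pole there.
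\end{lem}

\begin{proof}
Apply Cauchy's estimates to the kernel. They give a uniform lower bound for the radius of convergence of $X$ at points near $p_0$.
\end{proof}

Expand a product $\Phi(x)=v_1(x_1)\cdots v_n(x_n)$ about $o$ and continue it by this lemma. We obtain a function $|\Phi(x)\ra$ on $\cT^n$, with values in the completion of $W$, which is holomorphic once its own poles are cleared. The inner products are the correlators $\la\Psi^*(\bar x')\Phi(x)\ra$. For $\Psi=\Phi$ we call this the \emph{Gram function} of $\Phi$.

\begin{thm}\label{val}
A component of a primary of twist two has valence at most two in every correlator.
\end{thm}

\begin{proof}
Let $L=\{v:\bar hv=v\}$. By covariance it suffices to treat $u\in L$, placed at a point $(z,t,0)$. For $u,v\in L$ the coefficient of $t^m$ in $Y(u,(z,t,0))v$ has $\bar h=m+2$, and $\ker\bar h=\C\vac$. Hence for $B=u$ and $B'=v$,
\begin{equation}\label{line}
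\la B'(t')B(t)S\ra=\la B'(t')B(t)\ra\la S\ra+\frac{\la[B',B](t)S\ra}{t'-t}+(\text{regular at }t'=t).
\end{equation}
This defines $[v,u](t)$, which sits at two points $(z_i,t,0)$. Its expansion in $z_1-z_2$ has coefficients in $L$. So \eqref{line} also holds when $B$ and $B'$ are such brackets.

To \emph{link} a field at $y=(w,s,r)$ to $x=(z_i,t,0)$, we substitute
\[
w=z_i+\frac{r\cdot r}{s-t}+\eta,\qquad\text{so that}\qquad\rho_{xy}=\eta(s-t),
\]
and take the coefficient of a fixed negative power of $\eta$. Linkings of different fields commute with each other and with the residue in \eqref{line}. They annihilate the first term of \eqref{line}. Being contour integrals, they can also be applied to vectors. Let $B^\sharp$ denote $B$ with at least one field linked to it.

\emph{Step 1. If some $\la B^\sharp S\ra$ has a pole between a point $x$ of $B$ and a point $y$ of $S$, then $\la[B^{\sharp*},B^\sharp]\ra\ne0$.}

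Otherwise the Gram function of $B^\sharp$ has no pole at $\bar t'=t$. Its other denominators are nonzero at a generic boundary point where $t$ is real, $\operatorname{Im}z_i>0$, and the linked points lie in $\cT$. By Lemma \ref{cont}, $|B^\sharp\ra$ continues to some $t$ with $\operatorname{Im}t<0$. There $\la B^\sharp S\ra$ is regular whenever the points of $S$ lie in $-\cT$. But $y=(w,t,0)$ with $\operatorname{Im}w<0$ lies in $-\cT$ and on the irreducible divisor $\rho_{xy}=0$. This is a contradiction.

\emph{Step 2. For $u,v\in L$ we have $\la[[u^{\sharp*},u^\sharp],[v^{\sharp*},v^\sharp]]\ra=0$.}

In the squared norm of $|u^\sharp(t_1+i\varepsilon)v^\sharp(t_2+i\varepsilon)\ra$, the coefficient of $\varepsilon^{-2}$ is
\[
-\tfrac14\la[u^{\sharp*},u^\sharp](t_1)\,[v^{\sharp*},v^\sharp](t_2)\ra .
\]
This is nonnegative for real $t_1\ne t_2$. By \eqref{line} it has at most a simple pole at $t_1=t_2$, so the residue vanishes. Here the starred variables are the conjugates of the unstarred ones. Such points are Zariski dense, so the residue vanishes identically.

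Now suppose that $u$ has a simultaneous pole with three fields $b_1,b_2,b_3$. Link $b_1$ and $b_2$ to $u$ so that the third pole survives. By Step 1, $\la[u^*,u]\,b_1^*b_2^*b_1b_2\ra$ is nonzero after all four linkings. Let $u^\sharp$ be $u$ with only $b_1$ linked. Then $B^\sharp=[u^{\sharp*},u^\sharp]$ has a pole with $b_2$, so $\la[B^{\sharp*},B^\sharp]\ra\ne0$ by Step 1. This contradicts Step 2 with $v^\sharp=u^{\sharp*}$.
\end{proof}

\section{Compatible multilocal fields}

In this section we construct a compatible class of fields in several variables, and show that $T$ is built from its simplest members.

\begin{de}
An \emph{$n$-local field of weight $\Delta$} is a series
\[
\Phi\in W[[x_1,\dots,x_n]][\rho_{x_ix_j}^{-1}]
\]
whose terms of degree $m$ have values in $W_{\Delta+m}$, and which satisfies $\Phi(x+c)=e^{c\cdot P}\Phi(x)$. We also allow finite sums of such series. The $x_i$ are the \emph{slots} of $\Phi$. The \emph{coefficients} of $\Phi$ are the Taylor coefficients of $\prod\rho^k_{x_ix_j}\Phi$ for large $k$.

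A set of multilocal fields containing $W$ is \emph{compatible} if every finite list of its members has a correlator in $\cR$ with the following two properties. Its expansion, when the slots of each member are brought together, is given by the correlators of the coefficients. The order of its pole between two slots is bounded in terms of the two members concerned.
\end{de}

Such correlators are unique. By Lemma \ref{cont}, Gram functions of compatible fields are positive on the tube. A slot is \emph{linear} if it has valence at most one in every correlator.

Let $\cE$ be the quotient of $\C[w,\xi][q(w)^{-1},q(w-\xi)^{-1}]$ by the sum of the two subrings in which only one of the two factors is inverted. It is filtered by copies of $\C[w,\xi]/(q(w),q(w-\xi))$. For $\xi\ne0$ the leading forms $q(w)$, $\xi\cdot w$ of this ideal form a regular sequence. So $\cE$ is projective over every affine open subset of $\{\xi\neq0\}$. In particular, the homogeneous linear maps $\lambda:\cE\to O=\C[\xi][q^{-1}]$ separate the elements of $\cE$.

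Let $u,v$ be components of primaries of twist two. Choose $k$ so that $q^kY(u,\xi)v$ has no pole, and let $C\in\prod_\Delta W_\Delta\otimes\cE$ be the class of
\[
q(\xi)^k\,Y(T_{\mu\nu},w)Y(u,\xi)v .
\]

\begin{prop}\label{double}
After multiplying $\lambda$ by a power of $q$, the expression $C_\lambda(x,y)=e^{y\cdot P}(\lambda C)(x-y)$ is a power series. The fields $C_\lambda$, for all choices of the data, form with $W$ a compatible set. In this set the slots of the $C_\lambda$ are linear, and Theorem \ref{val} remains true.
\end{prop}

\begin{proof}
Let $F\in\cR$ have valence at most two at $w$, and let $\cR'$ be the ring of the points other than $w$. The term $F_{\{wx,wy\}}$ of Lemma \ref{pf} has a class $[F]\in\cE\otimes\cR'$, where $\xi=x-y$. Put $\lambda F=(\lambda\otimes1)[F]$. This operation raises no pole order, except along $xy$.

Let $\Gamma$ be a star, possibly empty, which does not involve $w$ and does not contain $xy$. We claim that
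\begin{equation}\label{star}
F\in\cR^{wx}+\cR^{wy}+\sum_{\epsilon\in\Gamma}\cR^\epsilon\quad\Longrightarrow\quad\lambda F\in\sum_{\epsilon\in\Gamma}\cR'^{\epsilon}.
\end{equation}
Indeed, $\cE\otimes(\cR'/\sum\cR'^\epsilon)$ is filtered by copies of the coordinate ring of the family of smooth quadric surfaces $\rho_{wx}=\rho_{wy}=0$ over an open subset of $Z_\Gamma$. This ring is a domain, in which the remaining $\rho_{wx_j}$ are nonzero. So inverting them is injective, and \eqref{star} follows. The case $\Gamma=\emptyset$ shows that $\lambda F$ is well defined.

Next, fix $x,y$ with $\rho_{xy}\ne0$, and consider $F=\la T_{\mu\nu}(w)u(x)v(y)b(y')\ra$ for arbitrary $b$. By Theorem \ref{val}, its double polar part is regular on the affine surface $\rho_{wx}=\rho_{wy}=0$. By conformal covariance it is regular on the closure of this surface in $\mathcal Q$, as a section of a fixed bundle. Its order is bounded, so it lies in a finite-dimensional space independent of $b$ and $y'$.

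Hence the components of $C$ span a submodule of $\cE$ of finite rank. The localization of $\cE$ at the prime $(q)$ is free over a discrete valuation ring, so $\lambda$ has bounded denominators on this submodule. This proves the first assertion.

The operation $\lambda$ commutes with the expansions which define correlators. We obtain the correlators containing several $C_\lambda$ by applying it repeatedly. By \eqref{star}, each application preserves the valence bounds at the other points and lowers those at $x$ and $y$ to one.
\end{proof}

To \emph{fuse} a slot $w$ into a slot $x$ of the same field, we put $w=x+\xi$, expand in $\xi$, and take a coefficient with respect to a basis of functions $H(\xi)q(\xi)^m$. The coefficients with $m<0$ are the \emph{polar coefficients}. This is the analogue of the $n$-th products of \cite{Li}.

Let $\cC$ be the smallest class which contains $W$ and the $C_\lambda$, and is closed under the following operations: linear combinations, products, relabelling of slots, derivatives, multiplication by translation invariant elements of $\cR$, and fusion.

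\begin{prop}\label{closure}
The class $\cC$ is well defined, compatible, and closed under $*$. Furthermore:
\begin{enumerate}
\item[(a)] If a family of slots has uniformly bounded poles with each element of $W$, then it has uniformly bounded poles with each element of $\cC$.
\item[(b)] An operation does not increase the valence of a slot that it does not involve.
\item[(c)] If $x$ is linear and $w$ has valence at most $d$, where $d\ge1$, then the polar coefficients have valence at most $d-1$ at $x$.
\end{enumerate}
\end{prop}

\begin{proof}
To define $\Phi\Psi$, clear the poles of $\Phi(x+c)\Psi(x')$ and expand in $x,x'$. By compatibility, each coefficient is an operator product with no singularity at $c=0$, so we may put $c=0$. A fusion amounts to clearing $\rho_{wx}$, differentiating a fixed number of times, and putting $w=x$.

All the operations commute with the expansions which define correlators. The new pole orders are bounded in terms of the old ones. This proves compatibility and (a). For (b), apply the operation to each term in Lemma \ref{pf}.

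For (c), Lemma \ref{pf} at $x$ allows us to assume that the correlator has no pole at $x$ other than $wx$. Lemma \ref{pf} at $w$ then writes it, modulo $\cR^{wx}$, as a sum of terms with at most $d-1$ further poles at $w$.
\end{proof}

For $X\in\g$ and a slot $x$, let $Q^X_x$ be the operation of inserting the closed form attached to $T$ and $X$, and integrating over a small sphere about $x$. Let $g^X_x$ be the same operation with the vector field $X$ translated to $x$. It is a linear combination of polar coefficients. So it acts on $\cC$ and preserves linearity of slots.

The commutator of two such integrals is computed from the action of $\g$ on $T$, as in \eqref{der}. Hence the $g_x$, for the different slots $x$, are commuting representations of $\g$. Since $Q_x^X$ commutes with derivatives, the operators
\[
\nabla_{x,\mu}=\frac{\p}{\p x^\mu}-g_x^{P_\mu}
\]
commute with each other and with all these representations.

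We call a slot \emph{flat} if $\nabla_x\Phi=0$. Elements of $W$ are flat, and $\sum_x\nabla_x=0$ on every field. If all slots are flat, then $\sum_xg_x^D$ is the weight. If a slot has no pole with $T$, then $g_x$ annihilates the field.

\begin{lem}\label{pair}
Let $x,x'$ be linear flat slots of $\Theta\in\cC$. Then the polar coefficients of $\Theta$ along $xx'$ do not depend on $x$, and $(Q^X_x+Q^X_{x'})\Theta$ has no pole along $xx'$.
\end{lem}

\begin{proof}
The operator $Q_x^X+Q_{x'}^X$ is an integral over one sphere enclosing both points. So it commutes with taking the polar part. It annihilates the polar coefficients, since by Proposition \ref{closure}(c) they have no poles at $x$. The first assertion is the case $X=P_\mu$.
\end{proof}

Let $\cB$ be the space of bilocal fields $\Phi(x,y)\in\cC$ with both slots linear. It contains the \emph{scalars} $f(x-y)\vac$, $f\in O$. The polar coefficients of $\Phi\in\cB$ along $xy$ have no pole with $T$, so they lie in $\C\vac$. Thus $\Phi^\circ=\Phi-\la\Phi\ra\vac$ is a power series.

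\begin{prop}\label{TinB}
The stress tensor lies in the span $W'$ of the coefficients of products of elements of $\cB$.
\end{prop}

\begin{proof}
The space $W'$ is stable under $\g$ and $*$. Let $J$ be the component of $T$ orthogonal to $W'$. For $\Phi\in\cB$, each polar coefficient $\Theta$ of $J(w)\Phi(x,y)$ lies in $\cB$, by Proposition \ref{closure}(c). Since $\la J\Phi\Theta^*\ra=0$, we have $\la\Theta\Theta^*\ra=0$, and so $\Theta=0$. Thus $J$ has no pole with any element of $W'$.

Suppose $J\ne0$. Then $Y(T,\xi)J$, and hence $Y(J,\xi)J$, has a pole modulo $\C\vac$. Let $k\ge1$ be its greatest order, over all components $u,v$ of $J$. Let $\varphi$ be a homogeneous linear functional vanishing on $W'$, and put
\[
F=q(\xi)^k\,\varphi\big(Y(T_{\mu\nu},w)\big(Y(u,\xi)v-\la u(\xi)v(0)\ra\vac\big)\big).
\]
Since $\varphi$ annihilates the coefficients of all $C_\lambda$, the class of $F$ in $\cE$ is zero. So $F=F_1+F_2$, where $F_1$ has a pole only along $q(w-\xi)=0$ and $F_2$ only along $q(w)=0$.

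Integrating about $w=\xi$, we see that $q^k\p_\mu\varphi(Y(u,\xi)v)$ is a polynomial. Hence $\varphi(Y(u,\xi)v)$ has a pole of order less than $k$. It follows that the coefficients of the poles of order $k$ lie in $W'$. Let $b$ be one of them, nonzero and of positive weight. Like $J$, it has no pole with $b^*\in W'$. So $\la b^*b\ra=0$, a contradiction.
\end{proof}

\section{Free fields}

In this section we identify $W$ with an algebra of invariants of free fields, and then prove the main theorem.

From now on a \emph{type} $R=(\Delta_R,j_1,j_2)$ is the type of a nontrivial unitary module with $\Delta_R+j_1+j_2\in\Z$. It is \emph{odd} if $j_1+j_2\notin\Z$. Put $\bar R=(\Delta_R,j_2,j_1)$. Let $\cD_R(\xi)$ be the two-point function of the generalized free fields of types $\bar R$ and $R$. It is rational and positive on the tube, and $\cD_{\bar R}(-\xi)=\pm\cD_R(\xi)$, with the minus sign for odd $R$. An invariant two-point function of primaries of types $R'$ and $R$ is a multiple of $\cD_R$ if $R'=\bar R$, and is zero otherwise \cite{Ma}.

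A slot $x$ is \emph{free of type $R$} if it is linear and flat, and the field carries a Lorentz index which makes it a primary multiplet of type $R$ for $g_x$. Let $I(R_1,\dots,R_n)$ be the space of fields in $\cC$ with $n$ slots, all free, of the indicated types. We put $I(\emptyset)=\C$, and write $I$ for the sum of all these spaces.

\begin{prop}\label{B}
The space $\cB$ is spanned by the scalars, and by polynomial multiples of derivatives of components of elements of the spaces $I(R,R')$ and $I(R)$.
\end{prop}

\begin{proof}
\emph{Step 1: a uniform bound.} Let $\Phi\in\cB$ be homogeneous. Let $Z$ range over the components of $\nabla$. If $\Phi$ is flat modulo scalars, let $Z$ range also over $g^D$ and the Lorentz generators. We claim that $\la\Theta'^*\Theta\ra$ has bounded poles between the slots of $\Theta$ and $\Theta'^*$, as $\Theta,\Theta'$ range over all monomials in the $Z_x,Z_y$ applied to $\Phi$.

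Let $x,x'$ be slots of different factors. Up to terms with no pole along $xx'$, the operator $Z_x+Z_{x'}$ is the sum of an integral over a sphere enclosing both points and a vector field tangent to $\rho_{xx'}=0$. So it preserves any bound along $xx'$ that holds in all correlators. Operators at other slots do the same.

If $x'$ is the slot of an element of $W$, then the $Z_{x'}$ act on a finite-dimensional space, and we get a bound uniform in $\Theta$. By Proposition \ref{closure}(a), the same holds if $x'$ is a slot of $\Phi^*$. The claim now follows by induction on the length of the monomial defining $\Theta'$.

\emph{Step 2: flat fields.} The Gram functions of the $(\nabla^m\Phi)^\circ$ have a fixed denominator, and their degrees tend to $-\infty$. So $\nabla_x=-\nabla_y$ is locally nilpotent on $\cB$ modulo scalars. By Taylor's formula this quotient equals $\C[x-y]\otimes\cF$, where $\cF=\ker\nabla$ is a $\g\oplus\g$-module.

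Homogeneous Gram functions of a fixed degree and denominator are determined by finitely many Taylor coefficients. Since each $W_\Delta$ is finite-dimensional, we conclude:
\begin{equation}\label{fin}
\begin{gathered}
\text{a space of power series in $\cC$ of fixed weight, whose Gram functions}\\
\text{have bounded poles, is finite-dimensional.}
\end{gathered}
\end{equation}
By Step 1, the dilatations and Lorentz generators therefore act locally finitely on $\cF$.

\emph{Step 3: the weights.} Let $\Phi\in\cF$ be a generalized eigenvector of $g_x^D$, with eigenvalue $\delta$. We claim that either $g_x\Phi=0$ or $\operatorname{Re}\delta\ge1$. Let $\cG(x',y',x,y)$ be the Gram function of $\Phi^\circ$.

If $\cG$ has no pole along $xx'$, then $|\Phi^\circ\ra$ continues across the real points $x$. As in Step 1 of the proof of Theorem \ref{val}, the slot $x$ then has no poles at all, and $g_x\Phi=0$.

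Otherwise fix a generic $y\in\cT$ and put $y'=\bar y$. By Lemma \ref{pair}, the polar part along $xx'$ is $f(x'-x)/q^k$, homogeneous of degree $-2\operatorname{Re}\delta$, where $k\ge1$ and $q\nmid f$. After a real Lorentz transformation, $f(z,0,0)=cz^l$ with $c\ne0$. Rescale $x$ and $x'$ by $(z,t,r)\mapsto(z,\varepsilon^2t,\varepsilon r)$ and let $\varepsilon\to0$. We find that $c(\bar z'-z)^l/q(\bar x'-x)^k$ is a positive kernel on $\cT$.

At $r=r'=0$ this kernel is proportional to $(\bar z'-z)^{l-k}$. It is bounded under real translations of $z$, so $l\le k$. If $l=k$, the vector at $(z,t,0)$ would not depend on $z$, whereas its inner product with a vector with $r'\cdot r'\ne0$ does. So $l<k$, and $2\operatorname{Re}\delta=2k-l\ge2$.

\emph{Step 4: unitarity.} Let $\cF_0=\ker g_x+\ker g_y$. By Step 3, it is the sum of the joint generalized eigenspaces of $g_x^D,g_y^D$ with an eigenvalue zero.

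Let $\Phi$ lie in the sum of the other eigenspaces. By Lemma \ref{pair}, the polar parts of $\cG$ along $xx'$ and along $yy'$ are one and the same function $\cG_1(x'-x,y'-y)$. Its terms have degree at most $-2$ in each argument. The edges $xy'$ and $yx'$ give a similar function $\cG_2$. Then $\cG-\cG_1-\cG_2$ is a polynomial of negative degree, hence zero. Translating $y,y'$ to infinity in a real direction shows that $\cG_1$ is a positive kernel.

Evaluating $\cG_1$ at $x=y=o$ and $x'=y'=\bar o$ gives a positive Hermitian form on $\cF/\cF_0$. By Lemma \ref{pair} it is invariant under both copies of $\g$. It is definite: its radical is a submodule on which $\cG_1$ vanishes, and by Step 3 such a submodule contains no eigenvector. So $\cF/\cF_0$ is unitary, with weights bounded below. It is therefore a direct sum of tensor products of unitary lowest weight modules.

Lift a primary of type $(R,R')$ to an eigenvector $\Phi\in\cF$, and apply $g_x^Dg_y^D$. This operator annihilates scalars, so the result is an exactly flat eigenvector in $\cB$. It is still primary. Indeed, $g_x^{K_\mu}\Phi\in\cF_0$ vanishes unless $\Delta_R=1$. In that case it is a Lorentz vector annihilated by $g_x$, so it vanishes too. We thus obtain an element of $I(R,R')$.

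Finally, $\cF_0$ is spanned by fields $v(x)$ and $v(y)$, with $v\in W$ linear. Such $v$ form a submodule of $W$, which is generated by the $I(R)$.
\end{proof}

By Lemma \ref{pair}, the polar part between two free slots is an invariant two-point function. For adjacent slots $x',x$ of types $\bar R,R$ it has the form $\cD_R(x'-x)\,c(\Theta)$, where $c(\Theta)$ is a field in the remaining slots. We call $c(\Theta)$ the \emph{contraction}. For other pairs of types there is no pole.

We let permutations act on free slots with the Koszul sign for odd types. This defines all contractions and makes them symmetric. Since $W$ has integer spins, a nonzero element of $I$ has an even number of odd slots.

For $\Phi\in I$ let ${:}\Phi{:}=\sum_m(-1)^{|m|}\cD_mc_m(\Phi)$, summed over the partial matchings $m$ of the slots. Its poles cancel in pairs. If $\Phi$ has at least one slot, then $\la{:}\Phi{:}\ra$ is a polynomial of negative degree, hence zero. This gives Wick's formula
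\begin{equation}\label{wick}
\la\Phi\ra=\sum_{m\ \text{perfect}}\cD_m\,c_m(\Phi).
\end{equation}
The field $\Phi$ is determined by ${:}\Phi{:}$ and its contractions. So by \eqref{fin} and induction, each $I(R_1,\dots,R_n)$ is finite-dimensional.

Suppose that $\Theta$ has some distinguished free slots. Let $c(\Theta^*\Theta)$ be the result of contracting each of them with its mirror image. Then $\la c(\Theta^*\Theta)\ra$ is a positive kernel in the remaining slots. Indeed, it is a rescaled limit of the Gram function, as the distinguished slots tend to real points.

\begin{lem}\label{unit}
There are elements $1_R\in I(R,\bar R)$ whose contraction with any free slot of type $R$ is the identity. If $\Theta\ne0$, then $\la c(\Theta^*\Theta)\ra\ne0$.
\end{lem}

\begin{proof}
Let $\Psi\in I$ have one or two slots, and suppose that $c(\Psi^*\Psi)=0$. By \eqref{wick} and the Cauchy--Schwarz inequality, ${:}\Psi{:}=0$. So $\Psi$ is a scalar, and hence zero.

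Thus $I(R,\bar R)$, with contraction as product, is a finite-dimensional algebra with a positive involution. It has a unit $1_R$. For $\Psi$ as above, the element $\Psi'=\Psi-c(\Psi1_R)$ satisfies $c(\Psi'^*\Psi')=0$. So $\Psi'=0$.

Now let $x$ be a free slot of type $R$ of any $\Theta$. The corresponding slot of $\Theta-c(1_R\Theta)$ has zero contraction with every such $\Psi$. By Propositions \ref{B} and \ref{TinB} it has no pole with $T$, so $g_x^D$ annihilates it. Since $\Delta_R\ne0$, we get $\Theta=c(1_R\Theta)$.

Consequently each $\la S\Theta\ra$ is the pairing of $\Theta$ with $S\prod1_R$ under the positive form above. The last assertion follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{thm}\label{free}
There is an isomorphism $W\cong F^G$. Here $F$ is generated by finitely many free massless scalar, Weyl and Maxwell fields, and $G$ is a compact group acting unitarily on their multiplicity spaces.
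\end{thm}

\begin{proof}
Form a category whose objects are finite sequences $\mathbf R$ of types. Put $\Hom(\mathbf R,\mathbf R')=I(\mathbf R',\bar{\mathbf R})$, where $\bar{\mathbf R}$ is the conjugate sequence in reverse order. Composition is contraction, and the tensor product is the product of fields. The elements $1_R$ provide the identities, the symmetry and the conjugates.

By Lemma \ref{unit}, this is a symmetric tensor category with a positive involution, finite-dimensional morphism spaces, conjugates and simple unit. Transposition is an anti-isomorphism $I(R,\bar R)\to I(\bar R,R)$, so it takes $1_R$ to $1_{\bar R}$. Hence every object has statistics phase $+1$.

By the Doplicher--Roberts theorem \cite{DR,Mu}, such a category, completed under direct sums and subobjects, is the category of finite-dimensional unitary representations of a compact group $G$. So there are representations $M_R$, with $M_{\bar R}=M_R^*$, and isomorphisms
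\[
I(R_1,\dots,R_n)\cong(M_{R_1}\otimes\cdots\otimes M_{R_n})^G
\]
which respect products, permutations, contractions and $*$.

Let $F$ be generated by generalized free fields with multiplicity spaces $M_R$. By \eqref{wick}, the elements of $I$ have the same correlators as the invariant products of these fields. Let $W''\subset W$ be the span of their coefficients. Two-point functions are nondegenerate on both sides, so $W''\cong F^G$.

By Propositions \ref{TinB} and \ref{B}, $T\in W''$. Since $T$ has twist two, it is the sum of a linear term and terms bilinear in massless fields. If $M_R\ne0$, then $g_x^D\la1_R\ra=\Delta_R\la1_R\ra\ne0$. So $T$ contains a term bilinear in fields of types $R$ and $\bar R$. Hence $R$ is massless and $2\Delta_R\le4$, so it is a scalar, Weyl or Maxwell type.

It remains to prove that $W''=W$. Suppose not. Consider the nonzero homogeneous $\Theta\in\cC$ which have one slot $w$ and further free slots of types $R_i$, and which satisfy $\la\Theta\Phi\ra=0$ for all $\Phi\in I$. An element of $W$ orthogonal to $W''$ is an example. Write the weight of $\Theta$ as $\delta+\sum\Delta_{R_i}$, so that $\delta\in\frac12\Z$.

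By Lemma \ref{unit}, $\la c(\Theta^*\Theta)\ra$ is a nonzero positive kernel. It is a function of $\bar w'-w$, homogeneous of degree $-2\delta$ and bounded under real translations. Hence $\delta\ge0$. Choose $\Theta$ with $\delta$ minimal.

Suppose that $w$ has a pole with a slot of type $R$ of some $\Psi\in I$. Write the polar part as $\sum f_\alpha\Theta_\alpha$, with the $\Theta_\alpha$ independent and homogeneous. Each $\Theta_\alpha$ is of the kind considered, with
\[
\delta_\alpha=\delta+\Delta_R+\deg f_\alpha .
\]
The $f_\alpha$ satisfy the field equation in $\cP$. By \eqref{box}, $f_\alpha=Hq^{-1-\deg H}$, which has degree $-2-\deg H$. Maxwell's equations exclude $\deg H=0$ when $\Delta_R=2$. In every case $\delta_\alpha<\delta$, a contradiction.

So $w$ has no pole with $I$, and hence none with $T$. The slot $w$ is flat, because the other slots are. Thus $\Theta$ does not depend on $w$, and it belongs to $I$. Then $\la\Theta\Theta^*\ra=0$ and $\Theta=0$, a contradiction.
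\end{proof}

We return to the theory $V$ and its stress tensor $T$, and obtain our main result.

\begin{thm}\label{main}
Let $V$ be a conformal field theory in the sense of Definition \ref{cft}, with a stress tensor $T$. Let $W$ be its subtheory of Huygens fields.
\begin{enumerate}
\item[(a)] $W\cong F^G$, where $F$ is generated by finitely many free massless scalar, Weyl and Maxwell fields, and $G$ is a compact group.
\item[(b)] Every conserved symmetric traceless primary of spin at least three belongs to $W$ and is bilinear in these fields.
\item[(c)] There is a subtheory $V'$ such that $T=T_W+T'$, where $T_W$ and $T'$ are stress tensors of $W$ and $V'$. Moreover $\la SS'\ra=\la S\ra\la S'\ra$ for all products $S$ of fields in $W$ and $S'$ of fields in $V'$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (a) is Theorem \ref{free}. Part (b) follows from Theorem \ref{detect}, since a primary of twist two in $F$ is bilinear.

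Put $T'=T-T_W$. Its charges annihilate $W$, so they commute with those of $T_W$. We obtain two commuting unitary actions $\g_W$ and $\g'$ of the conformal algebra, whose sum is the given action. Thus $V$ is a direct sum of tensor products of lowest weight modules. Let $V'$ be the subtheory annihilated by $\g_W$.

By Lemma \ref{skew}, $\g_W$ acts trivially on the closed forms attached to $T'$, modulo exact forms. The same holds for the component of $T'$ in each tensor product. If this component is nonzero, then $\g'$ acts on its forms, modulo exact ones, by the adjoint representation. There $P^\mu P_\mu\ne0$. So the $\g'$-factor is neither trivial nor massless, and it has twist at least two. Since $T'$ has twist two, the $\g_W$-factor is trivial. Hence $T'\in V'$.

Finally, $\la SS'\ra$ is invariant under $\g_W$. So it is homogeneous under dilatations of the points of $S$ alone. Shrink these points together and apply (C2). Only the vacuum term has the required degree, which gives $\la S\ra\la S'\ra$.
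\end{proof}

\begin{rem}
Suppose that $T$ is the only current of spin two, up to a factor, and that there is a current of higher spin. Then $T=T_W$ lies in a theory of free fields. This recovers the four-dimensional conclusion of \cite{AD1}, that the stress tensor has free correlators.
\end{rem}

\end{document}
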